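# Delocalization of Complex Eigenvalues in the Multi-dimensional non-Hermitian Anderson Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the delocalization predicted by Hatano and Nelson for the non-Hermitian Anderson model in every dimension $d\ge2$. For independent site and bond disorder with densities, almost surely every exponentially localized state is the gauge transform of a localized state of the Hermitian model, and so has a real eigenvalue. There is no restriction on the strength of the disorder or of the field, and the bond disorder may be arbitrarily weak. We also determine the form of the Green function wherever it decays exponentially. This second result covers constant hopping, and shows that delocalized energies accumulate at every non-real point of the limiting eigenvalue distribution. The main step is to prove that exponential decay forces the mean current per bond to be an integer. For an individual potential the prediction can fail.

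## 1 Introduction

Hatano and Nelson [HN1, HN2] reduced the depinning of vortex lines in a superconductor to the study of an Anderson model in an imaginary vector potential. On $\mathbb Z^d$ the operator is

$$(H^g\psi)(x)=q_x\psi(x)-\sum_{y\sim x}t_{xy}\,e^{g\cdot(y-x)}\psi(y).\tag{1.1}$$

Here $g\in\mathbb R^d$, the potential $q$ is real and random, and the hopping amplitudes $t_{xy}=t_{yx}>0$ are constant or random. A three-dimensional superconductor corresponds to $d=2$. We write $H^g_n$ for the operator (1.1) on the torus $(\mathbb Z/n\mathbb Z)^d$.

Formally $H^g=e^{-g\cdot x}H^0e^{g\cdot x}$. Suppose that $H^0\psi^0=z\psi^0$ and

$$|\psi^0(x)|\le Ce^{-|g\cdot x|-\kappa|x|}\quad\text{for some }C,\kappa>0.\tag{1.2}$$

Then $e^{-g\cdot x}\psi^0$ and $e^{g\cdot x}\psi^0$ are exponentially decaying right and left eigenvectors of $H^g$, and their eigenvalue $z$ is real. The theory of Hatano and Nelson rests on the converse assertion that there are no other localized states. This is what allows one to interpret the departure of an eigenvalue from the real axis as delocalization.

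In dimension one the situation is well understood (see also [B]).

1. Goldsheid and Khoruzhenko [GK1, GK2] proved that the non-real eigenvalues of $H_n^g$ lie on curves and are regularly spaced along them.

2. Goldsheid and Sodin [GS] proved that the eigenvalues are real in the regions where the Lyapunov exponent exceeds $|g|$.

3. The converse assertion is elementary. After the gauge transformation, decaying left and right eigenvectors have zero Wronskian. Hence they are proportional, and they give an $\ell^2$ eigenfunction of $H^0$.

For $d\ge2$ the Wronskian becomes a divergence-free vector field, which can decay without vanishing. The converse assertion is then *false* for individual potentials: Appendix B gives a bounded real potential on $\mathbb Z^2$ with an isolated, exponentially localized, non-real eigenvalue. For random potentials the problem has been studied numerically and heuristically [HN2, M, KR], and we know of no earlier proof of the assertion.

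In this paper we prove the following in all dimensions $d\ge2$.

- Almost surely, every localized state of $H^g$ comes from a Hermitian eigenfunction satisfying (1.2). In particular no non-real eigenvalue is localized (Theorem 3.3). This is the principal result.

- On a large torus, only a vanishing proportion of the eigenvalues are both localized and at a fixed distance from the real axis (Theorem 3.4).

- A Green function of $H^g$ which decays exponentially is either the gauge transform of a Hermitian one or strictly triangular (Theorem 3.2). At such non-real energies the logarithmic potential of the eigenvalues is given by the same formula as in one dimension (Theorem 3.5).

The proof has three steps. First, exponential decay of the Green function at one site with positive probability implies decay, with uniform constants, at all sites of a large cube. Second, cutting and gluing periodic samples shows that the winding number of the determinant is an integer multiple of the cross-section of the torus. Only the multiples $0,\pm1$ are possible, and each can be identified. Third, a spectral averaging argument passes from fixed energies to eigenvalues.

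Several ideas are borrowed. Winding numbers and Jensen's formula were applied to this model in [M, G+], and Ronkin functions [PR] to non-Hermitian lattices in [WSW]. Deducing delocalization from a quantized invariant is the strategy of Germinet, Klein and Schenker [GKS] for Landau Hamiltonians. Our quantization argument resembles the commensurability argument of Oshikawa [O]. The first step is a lattice unique continuation statement, in the spirit of [BLMS, DS], and its linear algebra is a quantitative version of the nullity theorem [FM]. The third step adapts the method of Simon and Wolff [SW].

*Remarks.* 1. Theorems 3.2 and 3.5, and the part of Theorem 3.3 concerning real eigenvalues, include constant hopping. Theorem 3.4 and the non-real part of Theorem 3.3 require the hopping to have a density, because two real parameters are needed to move an eigenvalue in the plane. We do not prove these two statements for constant hopping.

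2. Delocalization means here that the localization length is infinite. We do not claim that the eigenvectors are flat. Even for $d=1$ the right eigenvectors have a stretched exponential profile [S].

Section 2 introduces localized energies and establishes the uniform bound on the Green function. The main results are stated in Section 3 and proved in Section 4. Appendix A proves an estimate on singular values used in Section 2, and Appendix B contains the example mentioned above.

## 2 The localized energies

Fix $d\ge2$ and $g\in\mathbb R^d$. We use the following conditions, in which $K$ is a constant.

**C1** The $q_x$ are independent and identically distributed, $|q_x|\le K$, and their density exists and is bounded by $K$.

**C2** The $t_{xy}$ are independent, identically distributed, independent of $q$, and take values in $[K^{-1},K]$. They are either non-random or absolutely continuous.

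**C2\*** Condition C2 holds, and the $t_{xy}$ are absolutely continuous.

Conditions C1 and C2 are assumed throughout. The family $\omega$ of variables $\omega_x=(q_x,t_{x,x+e_1},\dots,t_{x,x+e_d})$ is called the *environment*. It ranges over a compact product space.

We write $|x|$ for the maximum norm, $B(x,r)$ for the corresponding closed ball, and $B_r=B(0,r)$. We put $A=H^g-z$ and denote by $A[I,I']$ its submatrix with rows $I$ and columns $I'$. Positive constants $C,c,c_1,\dots$ may depend on $d,K,g,z$ and on the decay rates. "With high probability" means with probability tending to one as the scale tends to infinity.

**Definition.** *A number $z\in\mathbb C$ is a localized energy if, with positive probability, the equation $Au=\delta_0$ has an exponentially decaying solution. Otherwise $z$ is a delocalized energy.*

The definition assumes neither invertibility of $A$ nor any moment bound.

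**Proposition 2.1.** *Let $z$ be a localized energy. There is $\kappa>0$ such that, almost surely, there is a matrix $G$ with $AG=GA=I$ each of whose rows and columns decays at rate $\kappa$. Every bounded solution of $Au=\delta_y$ equals $G(\cdot,y)$.*

*Proof.* Let $X=\{u:\sup_x|u(x)|e^{\kappa|x|}<\infty\}$. Choose $\kappa$ so that the event $\mathcal E=\{\delta_0\in AX\}$ has positive probability. By compactness $\mathcal E$ is a countable union of closed sets.

Let $B\ni0$ be finite. Let $s$ be the vector of the $q_x$, $x\in B$, together with the hopping amplitudes inside $B$ if these are random. Fix all other variables and write $A=A_0+M(s)$, where $M(s)$ is a $B\times B$ matrix linear in $s$. The set

$$\mathcal L=\{(u|_B,\,A_0u):\ u\in X,\ \operatorname{supp}A_0u\subset B\}$$

is a subspace of $\mathbb C^B\times\mathbb C^B$ which does not depend on $s$. The event $\mathcal E$ occurs exactly when $\delta_0=b+M(s)a$ for some $(a,b)\in\mathcal L$. This condition is the equality of the ranks of two matrices polynomial in $s$. Each rank is constant outside a Lebesgue null set, so the conditional probability of $\mathcal E$ is $0$ or $1$. Thus $\mathcal E$ is independent of every cylinder event, and $\mathbb P(\mathcal E)=1$.

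By translation invariance, almost surely $Au_y=\delta_y$ has a solution $u_y\in X$ for every $y$. The reflection $x\mapsto-x$ turns $A^T$ into a matrix with the same law as $A$. Hence there are also row vectors $v_x\in X$ with $v_xA=\delta_x$. For any bounded $u$ with $Au=\delta_y$ we have $u(x)=v_xAu=v_x(y)$. Put $G(x,y)=u_y(x)=v_x(y)$. $\square$

For the rest of this section $z$ is a localized energy. The random variables

$$C_y=\sup_x|G(x,y)|e^{\kappa|x-y|}$$

are finite and identically distributed. We have no information on their tails, but we can prove the following.

**Theorem 2.2.** *For every $\varepsilon>0$, with high probability $\max_{y\in B_R}C_y\le e^{\varepsilon R}$.*

The reason is that one large value of $C_y$ produces large values on a set of positive density. We need three lemmas.

**Lemma 2.3.** *Fix $y_0$ and put $f(y)=\sup_a|G(a,y)|e^{\kappa|a-y_0|}$. For all $x,y$ and $\lambda>0$,*

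$$\mathbb P\big(f(x)|G(x,y)|>\lambda f(y)\big)\le8K/\lambda .$$

*Proof.* Fix all variables except $s=q_x$. Let $s_0$ be a value for which the matrix $G_{s_0}$ exists, and put $\Delta(s)=1+(s-s_0)G_{s_0}(x,x)$. The resolvent identity shows that, whenever $G_s$ exists, $\Delta(s)\ne0$ and

$$G_s(\cdot,y)=F(s):=G_{s_0}(\cdot,y)-\frac{s-s_0}{\Delta(s)}\,G_{s_0}(\cdot,x)G_{s_0}(x,y).$$

It also gives $F'(s)=-G_s(\cdot,x)G_s(x,y)$.

Write $F(s)=(\alpha+s\beta)/\Delta(s)$ with vectors $\alpha,\beta$. In the norm defining $f$,

$$\frac{\|F'(s)\|}{\|F(s)\|}\le\frac{\|\beta\|}{\|\alpha+s\beta\|}+\frac{|\Delta'|}{|\Delta(s)|}.$$

By the triangle inequality, each term on the right exceeds $\lambda/2$ only on a set of $s$ of diameter at most $4/\lambda$. Now use C1. $\square$

Let $e$ be one of $e_1,\dots,e_d$. We call a pair $(W,P)$ of finite sets *admissible* if $W$ is disjoint from $P\cup(P+e)$. Its *support* is $W\cup P\cup(P+e)$, and its *matrix* is the square matrix $A[W\cup P,\,W\cup(P+e)]$.

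**Lemma 2.4.** *With high probability the following holds for all admissible pairs whose support $Z$ lies in $B_{3R}$. The matrix of the pair has at most $c_2|Z|/\log R$ singular values in $[0,R^{-2d-3}]$.*

This is proved in Appendix A. Put $m=\lceil\log R\rceil$ and $\theta=R^{-3d-4}$. For a finite set $S$ define

$$\mathcal N(S)=\{y\notin S:\ \operatorname{dist}(y,S)\le m,\ \ |G(x,y)|\ge\theta\text{ for some }x\in S\}.$$

**Lemma 2.5.** *There is $\eta>0$ such that, for large $R$ and on the event of Lemma 2.4, every non-empty $S\subset B_{2R}$ satisfies*

$$|\mathcal N(S)|\ge\eta m|S|^{(d-1)/d}.$$

*Proof.* By the Loomis–Whitney inequality [LW], there is a coordinate direction $e$ for which the number $p$ of lattice lines parallel to $e$ and meeting $S$ is at least $|S|^{(d-1)/d}$. Put $\eta=1/(10+10c_2)$, and suppose that $|\mathcal N(S)|<\eta mp$.

By the pigeonhole principle there is $j\in[1,m-1]$ such that the set $Y$ of points of $\mathcal N(S)$ at distance $j$ or $j+1$ from $S$ has $|Y|\le3\eta p$. Let $U$ be the set of points of $\mathcal N(S)$ at distance less than $j$ from $S$, and put $S'=S\cup U$. If $y\notin S'\cup Y$ is within two steps of $S'$, then $|G(x,y)|<\theta$ for all $x\in S$.

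Consider the row vectors $a$ supported in $S$ such that $aG$ vanishes on $Y$. They form a space of dimension at least $|S|-|Y|$. Let $v$ be the restriction of $aG$ to $S'$, extended by zero.

We have $aGA=a$. Thus $vA-a$ is supported within one step of $S'$, and it involves only the values of $aG$ at points outside $S'$ and within two steps of $S'$. Therefore, in the $\ell^2$ norm,

$$\|vA-a\|\le C\theta R^d\|a\|.$$

For large $R$ this gives $\|a\|\le C\|v\|$, so the map $a\mapsto v$ is injective. It also shows that the restriction of $vA$ to $S^c$ has norm at most $R^{-2d-3}\|v\|$. By the min-max principle, the matrix $A[S',S^c]$ has at most $|U|+|Y|$ singular values greater than $R^{-2d-3}$. The same is then true of each of its submatrices.

On each of the $p$ lines take the last point $x$ of $S$ in the direction $e$, and the least $k\ge1$ with $x+ke\notin U$. Let $P$ be the union of the segments $\{x,x+e,\dots,x+(k-1)e\}$, and put $W=U\setminus P$. The pair $(W,P)$ is admissible, and its support has $|U|+2p$ points. Its matrix is a submatrix of $A[S',S^c]$ of size $|U|+p$. Hence this matrix has at least $p-|Y|\ge(1-3\eta)p$ singular values in $[0,R^{-2d-3}]$.

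By Lemma 2.4 their number is at most $c_2(\eta m+2)p/\log R$, which is at most $3c_2\eta p$ for large $R$. This contradicts the choice of $\eta$. $\square$

*Proof of Theorem 2.2.* Fix $\epsilon\in(0,1)$. With high probability the conclusion of Lemma 2.5 holds. By Lemma 2.3 and the union bound, we also have with high probability

$$f(x)|G(x,y)|\le R^{3d+1}f(y)\qquad\text{for all }y_0,x,y\in B_{2R}.\tag{2.1}$$

Given $y_0\in B_R$, put $S_0=\{y_0\}$ and $S_{i+1}=S_i\cup\mathcal N(S_i)$. Take $k=\lfloor\epsilon R/m\rfloor$, so that $S_k\subset B(y_0,\epsilon R)$. By Lemma 2.5 the numbers $s_i=|S_i|^{1/d}$ satisfy

$$s_{i+1}\ge s_i+c\min(m,s_i).$$

They reach $m$ after $O(\log m)$ steps, and so $|S_k|\ge(c\epsilon R)^d$ for large $R$.

Since $\mathbb P(C_0>R)\to0$, Markov's inequality shows that with high probability fewer than $(c\epsilon R)^d$ points $y\in B_{2R}$ have $C_y>R$. Then, for every $y_0$, the set $S_k$ contains a point $y$ with $C_y\le R$. Applying (2.1) at most $k$ times, we obtain

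$$C_{y_0}=f(y_0)\le(R^{3d+1}/\theta)^kf(y)\le e^{(6d+5)\epsilon R}\,e^{\kappa\epsilon R}R .$$

As $\epsilon$ is arbitrary, the theorem follows. $\square$

## 3 Main results

### 3.1 Notations and auxiliary statements

Consider a periodic environment with periods $L_1,\dots,L_d\ge3$. For $w\in\mathbb C^d$, let $A_L^w$ be the matrix $H^w-z$ on the corresponding torus. Put

$$D(w)=\det A^w_L,\qquad\zeta_j=e^{L_jw_j},\qquad a_j=\prod_{i\ne j}L_i .$$

Let $\tau_j$ be the mean of $\log t_{x,x+e_j}$ over the torus. For $h\in\mathbb R^d$, let $\langle F\rangle_h$ be the mean of $F(h+i\vartheta)$ over $\vartheta\in[0,2\pi]^d$. Define

$$\mathcal R(h)=\frac{\langle\log|D|\rangle_h}{L_1\cdots L_d},\qquad\Omega=\{h:\ D(h+i\vartheta)\ne0\text{ for all }\vartheta\}.$$

**Proposition 3.1.**

*(i) $D$ is an even function of $w$ and a Laurent polynomial in $\zeta_1,\dots,\zeta_d$. Its extreme terms in $\zeta_j$ are $\zeta_j^{a_j}$ and $\zeta_j^{-a_j}$, with coefficients $\pm\prod_xt_{x,x+e_j}$.*

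*(ii) $\mathcal R$ is even and convex, and $\mathcal R(h)\ge|h_j|+\tau_j$ for all $j$.*

*(iii) On $\Omega$ the winding number $\nu_j=\langle\zeta_j\partial_{\zeta_j}\log D\rangle_h$ is a locally constant integer, $|\nu_j|\le a_j$, and $\partial_j\mathcal R=\nu_j/a_j$.*

*(iv) An open set on which $\mathcal R$ is constant is contained in $\Omega$.*

*(v) If $h\in\Omega$ and $\nu_j=\pm a_j$, then $h\pm se_j\in\Omega$ for all $s\ge0$, and $\mathcal R(h)=\pm h_j+\tau_j$.*

*Proof.* Evenness follows from $(A_L^w)^T=A_L^{-w}$. In the expansion of the determinant, the total displacement of a permutation in direction $j$ is a multiple of $L_j$. It is extreme only for the shifts by $\pm e_j$. This proves (i).

The mean of the plurisubharmonic function $\log|D|$ is convex in $h$. The rest of (ii), and (iii), follow from Jensen's formula and the argument principle in $\zeta_j$.

The Laplacian of $\log|D|$ in $(h,\vartheta)$ is a positive measure whose mean in $\vartheta$ is a multiple of $\Delta\mathcal R$. Over an open set on which $\mathcal R$ is constant, $\log|D|$ is therefore harmonic, and so finite. This proves (iv).

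In (v), all the zeros in $\zeta_j$ lie on one side of the circle $|\zeta_j|=e^{L_jh_j}$. Both claims follow. $\square$

Let $N(E)$ be the integrated density of states of $H^0$ (see [PF]). Put

$$U(z)=\int\log|z-E|\,dN(E),\qquad\tau=\max_j|g_j|+\mathbb E\log t_{xy}.$$

We now specify what is meant by a localized state.

**Definition.** *A pinned state with eigenvalue $z$ is an exponentially decaying solution $\psi$ of $H^g\psi=z\psi$ on $\mathbb Z^d$ with the following property. The equation $\varphi H^g=z\varphi$ has a solution of subexponential growth such that $\varphi(x)\psi(x)\ne0$ for some $x$.*

*A simple eigenvalue of $H_n^g$ is $(M,\beta)$-localized if its spectral projection has norm at most $M$ and its normalized eigenvector satisfies $|\psi(x)|\le Me^{-\beta|x-x_0|}$ for some $x_0$.*

The left eigenvector is not required to decay. The distance $|x-x_0|$ is measured on the torus. Almost surely all eigenvalues of $H_n^g$ are simple, since the discriminant is a non-zero polynomial in $q$.

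### 3.2 Statement of results

**Theorem 3.2.** *Assume C1–C2 and let $z\in\mathbb C$ be a localized energy. Then exactly one of the following statements holds almost surely.*

*(i) The kernel $e^{g\cdot(x-y)}G(x,y)$ is symmetric. Consequently $u^0(x)=e^{g\cdot x}G(x,0)$ solves $(H^0-z)u^0=\delta_0$ and satisfies (1.2).*

*(ii) For some non-random $e\in\{\pm e_1,\dots,\pm e_d\}$, we have $G(x,y)=0$ whenever $(x-y)\cdot e\le0$.*

Both cases occur, as the Neumann series shows: the first for large $|\operatorname{Im}z|$, and the second for fixed $z$ and large $|g_1|$.

**Theorem 3.3.** *Assume C1–C2. With probability one, every pinned state with a real eigenvalue has the form $e^{-g\cdot x}\psi^0$, where $\psi^0$ is an eigenfunction of $H^0$ satisfying (1.2). If C2\* holds, then with probability one there is no pinned state with a non-real eigenvalue.*

The exceptional event does not depend on the eigenvalue. Under C1 and C2\*, the pinned states are therefore exactly those described in the Introduction.

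**Theorem 3.4.** *Assume C1 and C2\*. For all $M,\beta,\delta>0$,*

$$\lim_{n\to\infty}n^{-d}\,\mathbb E\,\#\{(M,\beta)\text{-localized eigenvalues }z\text{ of }H_n^g\text{ with }|\operatorname{Im}z|\ge\delta\}=0 .$$

**Theorem 3.5.** *Assume C1–C2. If $z\notin\mathbb R$ is a localized energy, then $U(z)\ne\tau$ and*

$$n^{-d}\log|\det(H_n^g-z)|\longrightarrow\max\{U(z),\tau\}\quad\text{in probability}.\tag{3.1}$$

*If all points of an open disc in $\mathbb C\setminus\mathbb R$ are localized energies, then the expected number of eigenvalues of $H_n^g$ in any compact subset of the disc is $o(n^d)$.*

*Remarks.* 1. Formula (3.1) has the form found for $d=1$ in [GK1], where the non-real eigenvalues lie on the curve $U(z)=\tau$. By Theorem 3.5, all non-real points of this curve are delocalized in every dimension. Delocalized energies also accumulate at every non-real point of the support of any limit of the mean eigenvalue distributions.

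2. Non-real eigenvalues do occur in a positive proportion. Let $g=\gamma e_1$ with $\gamma$ large. Then $H_n^g$ is a weighted shift of size $e^\gamma$ plus a matrix of norm $O(1)$, so all its eigenvalues satisfy $e^\gamma/(2K)\le|z_k|\le2Ke^\gamma$. On the other hand, $\sum z_k^2=\operatorname{tr}(H_n^g)^2=O(n^d)$ uniformly in $\gamma$. Since $2(\operatorname{Im}z)^2=|z|^2-\operatorname{Re}z^2$, a positive proportion of the eigenvalues have $|\operatorname{Im}z_k|\ge1$.

## 4 Proofs

Until the proof of Theorem 3.3, $z$ is a localized energy and $\kappa$ is as in Proposition 2.1. Let $n$ be large and put $r=\lfloor n/100\rfloor$. All $o(1)$ terms below refer to $n\to\infty$ and are uniform in the periods and environments considered.

Call a site $y$ *regular* if there is a function $u$ supported in $B(y,r)$ such that

$$\sum_x|u(x)|e^{\kappa|x-y|/2}\le e^{\kappa r/8},\qquad\sum_x|(Au-\delta_y)(x)|e^{\kappa|x-y|/2}\le e^{-\kappa r/4}.\tag{4.1}$$

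These functions form a compact convex set. Let $u_y$ be its element of least $\ell^2$ norm. Both the regularity of $y$ and the function $u_y$ depend only on the environment in $B(y,r+1)$.

If $C_y\le e^{\kappa r/10}$, then the restriction of $G(\cdot,y)$ to $B(y,r)$ satisfies (4.1). Theorem 2.2 therefore gives

$$\mathbb P(\text{all sites of }B_r\text{ are regular})=1-o(1).\tag{4.2}$$

We consider periodic environments with all periods in $[n,6n]$. Such an environment is called *regular* if all its sites are regular. In that case define the local current

$$I_j(x)=A(x,x+e_j)\,u_x(x+e_j)-A(x+e_j,x)\,u_{x+e_j}(x).$$

It depends only on the environment in $B(x,r+2)$. Let $\mathcal B=\{h\in\mathbb R^d:\sum_j|h_j-g_j|<\kappa/2\}$.

**Lemma 4.1.** *For a regular periodic environment we have $\mathcal B\subset\Omega$. Moreover, if $\operatorname{Re}w\in\mathcal B$, then*

$$(A_L^w)^{-1}(x,y)=e^{-(w-g)\cdot(x-y)}u_y(x)+O(e^{-\kappa r/8})\quad\text{for }|x-y|\le r,\tag{4.3}$$

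*and for every integer $k$*

$$\zeta_j\partial_{\zeta_j}\log D=\sum_{x:\,x_j=k}I_j(x)+o(1).\tag{4.4}$$

*In particular, the winding number $\nu_j$ on $\mathcal B$ is the integer nearest to the sum in (4.4).*

*Proof.* Let $T$ be the matrix on the torus whose $y$-th column is $e^{-(w-g)\cdot(x-y)}u_y(x)$, $x\in B(y,r)$. By (4.1), in the operator norm of $\ell^1$,

$$\|T\|\le e^{\kappa r/8},\qquad\|A_L^wT-I\|\le e^{-\kappa r/4}.$$

Hence $A_L^w$ has an inverse $\Gamma$, and $\|\Gamma-T\|\le2e^{-\kappa r/8}$. This proves (4.3).

For neighbours $x,y$ put $i(x,y)=A_L^w(x,y)\Gamma(y,x)-A_L^w(y,x)\Gamma(x,y)$. Then

$$L_j\,\zeta_j\partial_{\zeta_j}\log D=\operatorname{tr}\big(\Gamma\,\partial_{w_j}A_L^w\big)=\sum_xi(x,x+e_j).$$

Comparing the diagonal entries of $A_L^w\Gamma$ and $\Gamma A_L^w$ gives $\sum_{y\sim x}i(x,y)=0$. Consequently all $L_j$ sections $\{x_j=k\}$ contribute equally to the last sum. By (4.3), $i(x,x+e_j)=I_j(x)+O(e^{-\kappa r/8})$, because the factors containing $w-g$ cancel. A section has $O(n^{d-1})$ sites, and (4.4) follows. $\square$

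Let $\omega^{(n)}$ be the $n$-periodic environment which agrees with $\omega$ on a fundamental cube centred, as nearly as possible, at the origin. It defines $H_n^g$. The next lemma is the central point of the paper.

**Lemma 4.2.** *There is a non-random $J=J(n)\in\{-1,0,1\}^d$ such that, with high probability, $\omega^{(n)}$ is regular and $\nu_j=J_jn^{d-1}$ on $\mathcal B$ for all $j$.*

*Proof.* It suffices to treat $j=1$. Call a random periodic environment *locally standard* if its restriction to every cube $B(x,5r)$ has the product law of C1–C2. The torus is covered by a bounded number of cubes $B(x,r)$. By (4.2), a locally standard environment is therefore regular with high probability.

*Step 1: the winding number depends only on the periods.* Let $\omega,\omega'$ be independent locally standard environments with the same periods $L$. Define $\omega''$ to be $\omega$ on $0\le x_1<L_1/2$ and $\omega'$ on the rest of the torus. By independence, $\omega''$ is locally standard, so with high probability all three environments are regular.

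Apply (4.4) to the sections $x_1=\lfloor L_1/4\rfloor$ and $x_1=\lfloor3L_1/4\rfloor$. On the first, the currents of $\omega''$ are those of $\omega$. On the second, they are those of $\omega'$. Hence

$$\nu_1(\omega)=\nu_1(\omega'')=\nu_1(\omega').$$

First take for $\omega,\omega'$ two independent copies of the product law on the torus. We see that $\nu_1$ equals a non-random integer $\nu(L)$ with high probability. Then take an arbitrary locally standard $\omega$. We see that it has $\nu_1(\omega)=\nu(L)$ with high probability as well.

*Step 2: additivity.* Fix all periods except the second in $[n,3n]$, and write $\nu(a)$ for $\nu(L)$ with $L_2=a$. Let $a,b\in[n,3n]$. Let $\omega$ and $\omega'$ have the product laws on the tori with $L_2=a$ and $L_2=b$. Couple them so that they coincide on the slab $|x_2|\le20r$. Define an environment with $L_2=a+b$ by

$$\omega''_x=\omega_x\quad(0\le x_2<a),\qquad\omega''_x=\omega'_{x-ae_2}\quad(a\le x_2<a+b).$$

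By the coupling, $\omega''$ agrees with $\omega$ on $-20r\le x_2\le a+20r$. It agrees with the translate of $\omega'$ on $a-20r\le x_2\le a+b+20r$.

Thus $\omega''$ is locally standard. When the three environments are regular, the sum in (4.4) for $\omega''$ is exactly the sum of those for $\omega$ and $\omega'$. With high probability all three winding numbers take the values found in Step 1. Therefore

$$\nu(a+b)=\nu(a)+\nu(b)\qquad\text{for }a,b\in[n,3n].$$

*Step 3: quantization.* For $a,b\in[n,3n-1]$ we obtain

$$\nu(a+1)+\nu(b)=\nu(a+b+1)=\nu(a)+\nu(b+1).$$

So $\nu$ is affine on $[n,3n]$. Since $\nu(2n)=2\nu(n)$, it is linear there.

The same argument applies to $L_3,\dots,L_d$. With $L_1=n$ we conclude that $\nu(L)=J_1L_2\cdots L_d$ on $[n,3n]^{d-1}$. The coefficient $J_1$ is a mixed finite difference of the integer-valued function $\nu$, so it is an integer. Proposition 3.1(iii) gives $|J_1|\le1$. $\square$

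**Proof of Theorem 3.2.** We work with $\omega^{(n)}$ on the event of Lemma 4.2. By Proposition 3.1(iii), $\nabla\mathcal R=J$ on $\mathcal B$. For fixed $x,y\in\mathbb Z^d$ and $h\in\Omega$, put

$$\mathcal G_h(x,y)=\big\langle e^{w\cdot(x-y)}(A_L^w)^{-1}(x,y)\big\rangle_h .$$

The function being averaged is holomorphic and $2\pi i$-periodic in each $w_j$. Hence $\mathcal G_h$ is constant on each connected component of $\Omega$. Transposition gives $\mathcal G_{-h}(y,x)=\mathcal G_h(x,y)$.

By (4.3), $\mathcal G_g(x,y)=e^{g\cdot(x-y)}u_y(x)+o(1)$. For large $n$, the function $u_y$ is the same for $\omega^{(n)}$ and for $\omega$. Multiplying $Au_y-\delta_y$ by the bounded row $G(x,\cdot)$ and using (4.1), we find that $u_y(x)\to G(x,y)$ in probability. Thus

$$\mathcal G_g(x,y)\longrightarrow e^{g\cdot(x-y)}G(x,y)\quad\text{in probability}.\tag{4.5}$$

Suppose that $J(n)=0$ for infinitely many $n$. For these $n$, the even convex function $\mathcal R$ attains its minimum at all points of $\mathcal B$ and of $-\mathcal B$. It is therefore constant on their convex hull, which lies in $\Omega$ by Proposition 3.1(iv). So $\mathcal G_g=\mathcal G_{-g}$, which means that $\mathcal G_g$ is symmetric. By (4.5), so is $e^{g\cdot(x-y)}G(x,y)$. In particular

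$$u^0(x)=e^{g\cdot x}G(x,0)=e^{-g\cdot x}G(0,x).$$

The row and the column of $G$ both decay at rate $\kappa$, and (1.2) follows. This is case (i).

Otherwise there are an index $j$ and a sign such that $J_j(n)=\pm1$ for infinitely many $n$. Put $e=\pm e_j$. By Proposition 3.1(v), $\mathcal G_g=\mathcal G_{g+se}$ for all $s\ge0$.

Let $\operatorname{Re}w=g+se$ and $s\to\infty$. Then $A_L^w$ is $e^s$ times a weighted shift with bounded inverse, plus a bounded matrix. So $\|(A_L^w)^{-1}\|=O(e^{-s})$, and $\mathcal G_g(x,y)=0$ if $(x-y)\cdot e\le0$. By (4.5) this is case (ii).

If both cases held we would have $G=0$, which is impossible. $\square$

**Proof of Theorem 3.3.** By translation invariance and a countable union, it suffices to fix $M,\beta>0$ and consider pinned states with

$$\psi(0)=\varphi(0)=1,\qquad|\psi(x)|\le Me^{-\beta|x|},\qquad|\varphi(x)|\le Me^{\beta|x|/2}.$$

Call a function $\psi$ *exceptional* if $e^{g\cdot x}\psi$ does not satisfy (1.2). Since $H^0$ is self-adjoint, a pinned state with a non-real eigenvalue is exceptional.

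Put $\sigma=t_{0,e_1}$. Let $\hat\omega$ consist of the ratios $t_{0y}/\sigma$, $y\sim0$, and of all variables other than $q_0$ and the $t_{0y}$. Let $\Lambda$ be the diagonal matrix with entry $\sigma$ at the origin and $1$ elsewhere. Then

$$H^g-z=\Lambda\big(\hat A_z+\xi\,\delta_0\delta_0^T\big)\Lambda,\qquad\xi=\frac{q_0-z}{\sigma^2},\tag{4.6}$$

where $\hat A_z$ depends only on $z$ and $\hat\omega$, and $\hat A_z(0,0)=0$. Thus $q_0$ and $\sigma$ together act as a single complex rank-one perturbation.

Let $\mathcal Z(\hat\omega)$ be the set of $z\in\mathbb C$ for which there are $\xi\in\mathbb C$, a column $v$ and a row $\tilde v$ with

$$\begin{gathered}\hat A_zv=-\xi\delta_0,\qquad\tilde v\hat A_z=-\xi\delta_0^T,\qquad v(0)=\tilde v(0)=1,\\ |v(x)|\le KMe^{-\beta|x|},\qquad|\tilde v(x)|\le KMe^{\beta|x|/2}.\end{gathered}\tag{4.7}$$

Let $\mathcal Z_*(\hat\omega)$ be the subset on which $v$ can be chosen exceptional. A pinned state gives a solution of (4.7) with $v=\Lambda\psi/\sigma$, $\tilde v=\varphi\Lambda/\sigma$ and $\xi$ as in (4.6). So the eigenvalue of an exceptional pinned state lies in $\mathcal Z_*$.

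Given two solutions of (4.7), at $z$ and at $z'$, we evaluate $\tilde v'(\hat A_z-\hat A_{z'})v$ and obtain

$$\xi-\xi'=(z-z')\sum_{x\ne0}\tilde v'(x)v(x).$$

The sum is bounded by a constant. Hence $\xi=\xi(z)$ is a single-valued Lipschitz function on $\mathcal Z(\hat\omega)$.

We claim that

$$\mathbb P\big(z\in\mathcal Z_*(\hat\omega)\big)=0\quad\text{for each fixed }z\in\mathbb C.\tag{4.8}$$

Suppose that $z\in\mathcal Z_*(\hat\omega)$, and take an exceptional $v$. Put $\xi_0=(q_0-z)/\sigma^2$. For each $\sigma$, we have $\xi_0\ne\xi(z)$ for all but at most one value of $q_0$. By (4.6), the function

$$u=\frac{\Lambda^{-1}v}{\sigma(\xi_0-\xi(z))}$$

then solves $Au=\delta_0$. It decays exponentially, it is exceptional, and $u(0)\neq0$.

If this happened with positive probability, $z$ would be a localized energy and $u=G(\cdot,0)$. But $u(0)\ne0$ excludes case (ii) of Theorem 3.2, and an exceptional $u$ excludes case (i). This proves (4.8).

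The set $\{(\hat\omega,z):z\in\mathcal Z_*(\hat\omega)\}$ is a projection of a Borel set, so it is universally measurable. By (4.8) and Fubini's theorem, almost surely $\mathcal Z_*$ has zero area and $\mathcal Z_*\cap\mathbb R$ has zero length.

If there is an exceptional pinned state with real eigenvalue $z$, then

$$q_0=z+\sigma^2\xi(z),\qquad z\in\mathcal Z_*\cap\mathbb R .$$

Given $\hat\omega$ and $\sigma$, this confines $q_0$ to a Lipschitz image of a set of zero length. By C1 the probability of this is zero.

If there is a pinned state with non-real eigenvalue $z$, then

$$\sigma^2=-\frac{\operatorname{Im}z}{\operatorname{Im}\xi(z)},\qquad q_0=\operatorname{Re}z+\sigma^2\operatorname{Re}\xi(z),\qquad z\in\mathcal Z_* .$$

Given $\hat\omega$, this confines $(q_0,\sigma)$ to a locally Lipschitz image of a set of zero area. Under C1 and C2\*, the conditional law of $(q_0,\sigma)$ given $\hat\omega$ is absolutely continuous. So the probability is again zero. $\square$

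**Proof of Theorem 3.4.** Consider the $(M,\beta)$-localized eigenvalues with $|\operatorname{Im}z|\ge\delta$ and centre $x_0=0$. By translation invariance, it suffices to show that their expected number tends to zero.

Normalize the left eigenvectors by $\sum_x\varphi(x)\psi(x)=1$. Then $\|\varphi\|$ is the norm of the spectral projection, so $\|\varphi\|\le M$. Biorthogonality shows that the right eigenvectors of distinct such eigenvalues are at distance at least $1/M$ from one another. They all lie in the compact subset $\{|\psi(x)|\le Me^{-\beta|x|}\}$ of $\ell^2(\mathbb Z^d)$. Their number is therefore bounded independently of $n$, and it remains to show that the probability that one exists tends to zero.

Choose $\rho_0$ with $M^2\sum_{|x|>\rho_0}e^{-\beta|x|}\le1/2$. For $\rho>\rho_0$, let $\mathcal E_\rho$ be the event that there are $z$ and functions $\psi,\varphi$ on $\mathbb Z^d$ such that

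- $|\operatorname{Im}z|\ge\delta$, and $|z|$ does not exceed a fixed deterministic bound for $\|H_n^g\|$;
- the right and left eigenvalue equations hold on $B_\rho$;
- $|\psi(x)|\le Me^{-\beta|x|}$, $|\varphi(x)|\le M$, and $\big|\sum_{x\in B_{\rho_0}}\varphi(x)\psi(x)\big|\ge1/2$.

For $n>2\rho+10$, the existence of such an eigenvalue of $H_n^g$ implies $\mathcal E_\rho$. The events $\mathcal E_\rho$ decrease with $\rho$. By compactness, on their intersection there is a pinned state with a non-real eigenvalue. Theorem 3.3 now gives $\mathbb P(\mathcal E_\rho)\to0$. $\square$

**Proof of Theorem 3.5.** We work again on the event of Lemma 4.2. By (4.4), $\zeta_j\partial_{\zeta_j}\log D=O(n^{d-1})$ when $\operatorname{Re}w=g$. So $\log|D|$ varies by $O(n^{d-1})$ over the torus $|\zeta_j|=e^{ng_j}$, $1\le j\le d$. Hence

$$n^{-d}\log|\det(H_n^g-z)|=\mathcal R(g)+O(1/n).$$

The matrices $H_n^{i\vartheta}$ are Hermitian. After a unitary gauge transformation they differ from $H_n^0$ by rank $O(n^{d-1})$. As $z\notin\mathbb R$, it follows that $\mathcal R(0)\to U(z)$ in probability. Also $\tau_j\to\mathbb E\log t_{xy}$. In the next two paragraphs $o(1)$ is understood in probability.

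If $J=0$, then $\mathcal R=\mathcal R(0)$ on $\mathcal B$, so $\mathcal R(g)=U(z)+o(1)$. Proposition 3.1(ii) at the points $g\pm\frac\kappa4e_j$ gives $U(z)\ge\tau+\kappa/4+o(1)$.

If $J_j=\pm1$, then Proposition 3.1(ii) and (v) give $\mathcal R(g)=\tau+o(1)$. Moreover

$$\mathcal R(0)\le\mathcal R\big(g\mp\tfrac\kappa4e_j\big)=\mathcal R(g)-\kappa/4,$$

so $U(z)\le\tau-\kappa/4+o(1)$. The two cases together prove (3.1) and $U(z)\ne\tau$.

Now let all points of a disc be localized energies. The continuous function $U-\tau$ does not vanish on the disc, so it has constant sign there, and the limit in (3.1) is harmonic. The functions on the left of (3.1) are bounded in $L^2$ of the disc, uniformly in $n$ and $\omega$. Hence (3.1) holds in $L^1$ with respect to $z$ and $\omega$ jointly. For a smooth $\chi\ge0$ compactly supported in the disc, we conclude that

$$n^{-d}\,\mathbb E\sum_k\chi(z_k)=\frac1{2\pi}\,\mathbb E\int\Delta\chi(z)\,n^{-d}\log|\det(H_n^g-z)|\,d^2z\longrightarrow0 .\qquad\square$$

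## Appendix A

*Proof of Lemma 2.4.* Let $(W,P)$ be admissible with support $Z$, and let $\Delta$ be the determinant of its matrix. If $x,x'\in P$ are distinct and $A(x,x'+e)\ne0$, then $x'\cdot e<x\cdot e$. So $A[P,P+e]$ is triangular, with diagonal entries $A(x,x+e)$, and

$$|\det A[P,P+e]|\ge c^{|P|}.$$

The function $\Delta$ is affine in each $q_x$, $x\in W$, and the coefficient of $\prod_{x\in W}q_x$ is $\pm\det A[P,P+e]$. By C1, $\mathbb E|\alpha q_x+\alpha'|^{-1/2}\le C|\alpha|^{-1/2}$ for all complex $\alpha\neq0$ and $\alpha'$. Integrating out these variables one at a time gives

$$\mathbb E|\Delta|^{-1/2}\le C^{|Z|}.$$

There are at most $R^dC^k$ admissible pairs whose support is a connected subset of $B_{3R}$ with $k$ points. Choose $c_1$ large. By Markov's inequality and the union bound, with probability $1-O(1/R)$ all pairs with connected support in $B_{3R}$ satisfy

$$|\Delta|\ge R^{-2d-2}e^{-c_1|Z|}.$$

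Suppose that the matrix of such a pair has $l\ge1$ singular values in $[0,R^{-2d-3}]$. The other singular values are at most $C$, so $|\Delta|\le R^{-(2d+3)l}C^{|Z|}$. Since $(2d+3)l-(2d+2)\ge l$, we obtain $l\log R\le c_2|Z|$.

In general, split $Z$ into connected components. The points $x\in P$ and $x+e$ lie in the same component. So the matrix is block diagonal, and each block is the matrix of an admissible pair with connected support. Summing over the blocks completes the proof. $\square$

## Appendix B

The following example shows that Theorem 3.3 has no deterministic counterpart. Let $d=2$, $t_{xy}=1$ and $g=(\gamma,0)$, with $2\sinh\gamma>1$. Let $\Sigma$ be the union of the even rows $\{x_2\in2\mathbb Z\}$ and the two sites $a=(0,1)$, $b=(1,1)$. Put $q=0$ on $\Sigma$ and $q=Q$ elsewhere.

**Proposition B.1.** *For large $Q$, the operator $H^g$ has an isolated simple eigenvalue near $z=i$. Its left and right eigenvectors decay exponentially.*

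*Proof.* Let $H_\Sigma$ be the restriction of $H^g$ to $\ell^2(\Sigma)$. On a single even row the operator is $h=-e^\gamma S-e^{-\gamma}S^{-1}$, where $(S\psi)(k)=\psi(k+1)$. Its spectrum is an ellipse with semi-axes $2\cosh\gamma$ and $2\sinh\gamma$, and this ellipse surrounds $i$. For $z$ inside the ellipse,

$$h-z=-e^\gamma S(1-\lambda_1S^{-1})(1-\lambda_2S^{-1}),\qquad|\lambda_1|,|\lambda_2|<1 .$$

Thus $(h-z)^{-1}(k,l)$ vanishes for $k\le l$ and equals $-e^{-\gamma}$ for $k=l+1$.

The sites $a,b$ are adjacent to two even rows. The Schur complement of $H_\Sigma-z$ on $\{a,b\}$ is therefore

$$\begin{pmatrix}-z&-e^\gamma\\-e^{-\gamma}&-z\end{pmatrix}-2\begin{pmatrix}0&0\\-e^{-\gamma}&0\end{pmatrix}=\begin{pmatrix}-z&-e^\gamma\\e^{-\gamma}&-z\end{pmatrix}.$$

Its determinant is $z^2+1$. So $i$ is an isolated simple eigenvalue of $H_\Sigma$.

As $Q\to\infty$, the resolvent of $H^g$ converges in norm to $(H_\Sigma-z)^{-1}\oplus0$, uniformly on a small circle around $i$. For large $Q$, the corresponding Riesz projection of $H^g$ therefore has rank one.

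Conjugation by $e^{\pm\epsilon\min(|x|,\rho)}$ changes $H^g$ by $O(\epsilon)$ in norm, uniformly in $\rho$. For small $\epsilon$ the conjugated projections are thus bounded uniformly in $\rho$. Letting $\rho\to\infty$ gives the exponential decay of both eigenvectors. $\square$

In this example the even rows behave as in case (ii) of Theorem 3.2, and the odd rows as in case (i). The background carries one unit of winding for every two rows. Lemma 4.2 excludes such fractional values for independent disorder.

## References

[B] S. Barandun, *Anderson transition in disordered Hatano–Nelson systems*, arXiv:2603.18286.

[BLMS] L. Buhovsky, A. Logunov, E. Malinnikova, M. Sodin, *A discrete harmonic function bounded on a large portion of $\mathbb Z^2$ is constant*, Duke Math. J. 171 (2022).

[DS] J. Ding, C. K. Smart, *Localization near the edge for the Anderson Bernoulli model on the two dimensional lattice*, Invent. Math. 219 (2020).

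[FM] M. Fiedler, T. L. Markham, *Completing a matrix when certain entries of its inverse are specified*, Linear Algebra Appl. 74 (1986).

[G+] Z. Gong, Y. Ashida, K. Kawabata, K. Takasan, S. Higashikawa, M. Ueda, *Topological phases of non-Hermitian systems*, Phys. Rev. X 8 (2018), 031079.

[GK1] I. Ya. Goldsheid, B. A. Khoruzhenko, *Eigenvalue curves of asymmetric tridiagonal random matrices*, Electron. J. Probab. 5 (2000), paper 16.

[GK2] I. Ya. Goldsheid, B. A. Khoruzhenko, *Regular spacings of complex eigenvalues in the one-dimensional non-Hermitian Anderson model*, Comm. Math. Phys. 238 (2003).

[GKS] F. Germinet, A. Klein, J. H. Schenker, *Dynamical delocalization in random Landau Hamiltonians*, Ann. of Math. 166 (2007).

[GS] I. Goldsheid, S. Sodin, *Real eigenvalues in the non-Hermitian Anderson model*, Ann. Appl. Probab. 28 (2018), 3075–3093.

[HN1] N. Hatano, D. R. Nelson, *Localization transitions in non-Hermitian quantum mechanics*, Phys. Rev. Lett. 77 (1996), 570.

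[HN2] N. Hatano, D. R. Nelson, *Vortex pinning and non-Hermitian quantum mechanics*, Phys. Rev. B 56 (1997), 8651.

[KR] K. Kawabata, S. Ryu, *Non-Hermitian disordered systems*, arXiv:2603.20393.

[LW] L. H. Loomis, H. Whitney, *An inequality related to the isoperimetric inequality*, Bull. Amer. Math. Soc. 55 (1949).

[M] L. G. Molinari, *Non-Hermitian spectra and Anderson localization*, arXiv:0808.1241.

[O] M. Oshikawa, *Commensurability, excitation gap, and topology in quantum many-particle systems on a periodic lattice*, Phys. Rev. Lett. 84 (2000), 1535.

[PF] L. Pastur, A. Figotin, *Spectra of Random and Almost-Periodic Operators*, Springer, 1992.

[PR] M. Passare, H. Rullgård, *Amoebas, Monge–Ampère measures, and triangulations of the Newton polytope*, Duke Math. J. 121 (2004).

[S] P. G. Silvestrov, *Localization in an imaginary vector potential*, Phys. Rev. B 58 (1998), R10111.

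[SW] B. Simon, T. Wolff, *Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians*, Comm. Pure Appl. Math. 39 (1986).

[WSW] H.-Y. Wang, F. Song, Z. Wang, *Amoeba formulation of non-Bloch band theory in arbitrary dimensions*, arXiv:2212.11743.
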